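\documentclass[12pt]{amsart}

\usepackage[english]{babel}
\usepackage{a4wide}
\usepackage{amssymb,amsfonts,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\kk}{\Bbbk}
\newcommand{\bz}{{\bf z}}
\newcommand{\bx}{{\bf x}}
\newcommand{\by}{{\bf y}}
\newcommand{\FF}{\mathbb F}
\newcommand{\VV}{\mathbb V}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cB}{\mathcal B}
\newcommand{\cV}{\mathcal V}
\newcommand{\sP}{\mathsf P}
\DeclareMathOperator{\CT}{CT}
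\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}
\sloppy

\title[Canonical bases containing the global monomials]{Canonical bases containing the global monomials \\ on Calabi--Yau atlases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider any family of torus charts, over any field, with a common logarithmic volume form. We prove that the algebra of functions which are Laurent polynomials in all the charts has a basis, unique up to scalars, in which the ratio of any two distinct elements has constant term zero. This basis contains all global monomials, is valuatively independent, and is preserved up to scalars by all volume-preserving automorphisms. Every positive space is such a family of charts, so Cao's linear independence theorem is strengthened to a canonical basis theorem, and positivity is no longer needed. The same orthogonality relations determine a basis for the sections of any divisor on a complex log Calabi--Yau pair with maximal boundary. As an application, we prove for all Laurent phenomenon algebras of finite type that the cluster monomials form a basis and that the cluster complex is polytopal, as predicted by Lam and Pylyavskyy.
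\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Cluster monomials and canonical bases}
Fomin and Zelevinsky \cite{FZ02} expected the cluster monomials of a cluster algebra to lie in a canonical basis. Their linear independence was proved in the skew-symmetric case in \cite{CKLP13}, and in the skew-symmetrizable case in \cite{GHKK18}, where they appear among the theta functions. Cao \cite{Cao26} recently found a short proof by Newton polytopes which works for the global monomials on any {\em positive space}, that is, any family of torus charts related by subtraction-free birational maps \cite{FG09}.

Laurent phenomenon (LP) algebras \cite{LP16} have exchange relations which need not be subtraction-free. Lam and Pylyavskyy predicted that their cluster monomials are linearly independent and that, in finite type, these form a basis and the cluster complex is polytopal \cite[Section 1]{LP16}. The basis statement was proved for graph LP algebras in \cite{DTW25}. Polytopality was proved in rank three and characteristic zero by Daisey \cite{Dai26b}.

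A basis is {\em valuatively independent} for a set of valuations if each of them takes a linear combination to the least value of the basis elements involved. Theta functions have this property \cite{CMMM25}. Blum and Liu \cite{BL26} constructed valuatively independent bases for affine Calabi--Yau varieties and for ample line bundles on Calabi--Yau pairs. Fei \cite{Fei26} constructed them for upper LP algebras over a field. His bases contain the cluster monomials, which settles their linear independence. Both constructions involve choices, and valuatively independent bases are in general not unique. In this paper we single out one basis by an intrinsic condition, in a setting which includes all positive spaces and all LP algebras.

\subsection{Calabi--Yau atlases and main results}
Let $\kk$ be a field and $\FF$ a field of rational functions in $r\geq1$ variables over $\kk$. A {\em chart} is a tuple $\bz=(z_1,\ldots,z_r)$ with $\FF=\kk(\bz)$. Its {\em volume form} is
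\[\Omega_\bz=\frac{dz_1}{z_1}\wedge\cdots\wedge\frac{dz_r}{z_r}.\]

\begin{definition}
A {\em Calabi--Yau atlas} is a pair $\VV=(\FF,\{\bz_t\}_{t\in\mathbb T})$, where $\{\bz_t\}$ is a non-empty family of charts whose volume forms agree up to factors in $\kk^\times$. Its {\em coordinate algebra} is
\[\cU(\VV)=\bigcap_{t\in\mathbb T}\kk[\bz_t^{\pm1}].\]
A {\em global monomial} is an element of $\cU(\VV)$ of the form $\bz_t^m$ with $m\in\ZZ^r$. For $0\neq f\in\cU(\VV)$, we write $\sP_f^t$ for the Newton polytope of $f$ in the chart $\bz_t$.
\end{definition}

A chart $\bz$ and a weight $q\in\RR^r$ define the {\em monomial valuation} $v_{\bz,q}$ of $\FF$, given on Laurent polynomials by $v_{\bz,q}(\sum c_m\bz^m)=\min\{\langle q,m\rangle\mid c_m\neq0\}$. We call $q$ and $v=v_{\bz,q}$ {\em generic} if $q_1,\ldots,q_r$ are linearly independent over $\QQ$. In this case every $f\in\FF$ expands as a series $\sum c_m\bz^m$ with finitely many terms of weight below any given bound, and we define the {\em constant term}
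\[\CT_v(f)=c_0.\]
All charts of a Calabi--Yau atlas give the same generic valuations and the same constant terms (Lemma \ref{lem:charts}).

\begin{definition}
A basis $\cB$ of a subspace of $\FF$ is {\em orthogonal} if
\[\CT_v(b'/b)=0\]
for all distinct $b,b'\in\cB$ and all generic valuations $v$.
\end{definition}

For a single chart, the Laurent monomials satisfy these relations: they are the orthogonality relations for the characters of a torus. Our main result is that they have exactly one solution in general.

\begin{theorem}[Theorem \ref{thm:main}]\label{intro-main}
Let $\VV$ be a Calabi--Yau atlas over any field. Then $\cU(\VV)$ has an orthogonal basis $\cB$, unique up to rescaling its elements. It has the following properties.
\begin{itemize}
\item[(i)] Every global monomial is a scalar multiple of an element of $\cB$.
\item[(ii)] We have $f=\sum_{b\in\cB}\CT_v(f/b)\,b$ for all $f\in\cU(\VV)$ and all generic $v$.
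\item[(iii)] For $f\neq 0$ and every $t$, the polytope $\sP_f^t$ is the convex hull of the polytopes $\sP_b^t$ of those $b$ which occur in $f$. Equivalently, $\cB$ is valuatively independent for all monomial valuations.
\item[(iv)] Every $\kk$-automorphism of $\FF$ which preserves $\cU(\VV)$ and the line $\kk\Omega_{\bz_t}$ permutes the lines $\kk b$, $b\in\cB$.
\end{itemize}
\end{theorem}

We call $\cB$ the {\em canonical basis}. The hypothesis on volume forms cannot be dropped: for the two charts $x$ and $x+1$ of $\kk(x)$, the global monomials $1$, $x$, $x+1$ are linearly dependent. It is, however, weaker than positivity.

\begin{theorem}[Theorem \ref{thm:positive}]\label{intro-positive}
Every positive space is a Calabi--Yau atlas over $\QQ$.
\end{theorem}

Thus Theorem \ref{intro-main} contains Cao's linear independence theorem. It also extends his avoidance phenomenon from global monomials to a whole basis (Corollary \ref{cor:avoid}). In particular, every upper cluster algebra over $\QQ$ has a canonical basis containing the cluster monomials, with no assumption of skew-symmetrizability, full rank or finite generation.

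Over $\CC$, the torus charts can be dispensed with as well. Constant terms are then replaced by residues at the zero-dimensional strata of the boundary; see Section \ref{sec:pairs}.

\begin{theorem}[Theorem \ref{thm:pairs}]\label{intro-pairs}
Let $(X,D)$ be a complex log Calabi--Yau pair with maximal boundary, and let $L$ be any Weil divisor on $X$. Then each of $H^0(X,\mathcal O_X(L))$ and $\mathcal O(X\setminus D)$ has an orthogonal basis, unique up to rescaling. It is valuatively independent for all log canonical places of $(X,D)$.
\end{theorem}

Finally, we confirm the two predictions of Lam and Pylyavskyy in finite type.

\begin{theorem}[Theorem \ref{thm:finite}]\label{intro-finite}
Let $\mathcal A$ be an LP algebra of finite type over a unique factorization domain $S$. Then its cluster monomials, taken up to units of $S$, form an $S$-basis of $\mathcal A$, and $\mathcal A$ equals its upper LP algebra. Its cluster complex is the boundary complex of a simplicial polytope.
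\end{theorem}

\begin{remark}
(i) Comparing Newton polytopes across charts is the method of \cite{Cao26}. The link between volume forms and tropical points goes back to \cite{GHK15}. The Frobenius splitting of upper cluster algebras is studied in \cite{BMRS15}, and Fei \cite{Fei26} obtains his bases from the Cartier operator and specialization of linear systems. We use the same two tools in Proposition \ref{prop:replace}. The new point is that, for $b$ with smallest Newton polytope, the functional $\CT_v(-/b)$ does not depend on $v$. This is what makes a canonical choice possible.

(ii) Theorem \ref{intro-pairs} adds uniqueness to \cite[Theorems 1.1 and 1.2]{BL26} and removes affineness and ampleness. Blum and Liu also treat non-maximal and fractional boundaries, and degenerations, which we do not.

(iii) The canonical basis differs from the theta basis in general (Example \ref{ex:kronecker}). We prove no positivity for it, and we prove integrality only in the situations of Remark \ref{rmk:integral} and Theorem \ref{thm:finite}.
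\end{remark}

Section \ref{sec:results} contains the proofs of Theorems \ref{intro-main} and \ref{intro-positive}, and Section \ref{sec:pairs} that of Theorem \ref{intro-pairs}. In Section \ref{sec:application} we specialize to cluster algebras and LP algebras, compute an example, and prove Theorem \ref{intro-finite}.

\section{Canonical bases via constant terms}\label{sec:results}

\subsection{Monomial valuations and constant terms}
For a chart $\bz$, put $\partial_j=z_j\,\partial/\partial z_j$. These derivations act termwise on series expansions. Hence, for generic $v$ and $f\in\FF$,
\begin{equation}\label{eqn:deriv}
v(\partial_jf)\geq v(f)\quad\text{and}\quad\CT_v(\partial_jf)=0.
\end{equation}
If $\bz'$ is another chart, then $\Omega_{\bz'}=J\Omega_\bz$ with $J=\det(\partial_jz_i'/z_i')$. We also need the subspace
\[E=\sum_{j}\partial_j\FF=\{f\in\FF\mid f\Omega_\bz\text{ is exact}\}.\]
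By the second description, $E$ is the same for $\bz$ and $\bz'$ if $J\in\kk^\times$.

Two simple facts will be used repeatedly. First, generic weights are dense, and $v_{\bz,q}(f)$ is continuous in $q$ for fixed $f\neq0$. Second, a valuation trivial on $\kk$ whose values on $z_1,\ldots,z_r$ are linearly independent over $\QQ$ is monomial for $\bz$, because distinct monomials have distinct values.

\begin{lemma}\label{lem:charts}
Let $\bz,\bz'$ be charts with $\Omega_{\bz'}=J\Omega_\bz$ and $J\in\kk^\times$. Then $J=\pm1$. The two charts have the same monomial valuations and the same generic valuations, and they define the same functional $\CT_v$ for each generic $v$.
\end{lemma}

\begin{proof}
Let $v=v_{\bz,q}$ be generic, and write $z_i'=c_i\bz^{a_i}(1+\epsilon_i)$ with $c_i\in\kk^\times$ and $v(\epsilon_i)>0$. By \eqref{eqn:deriv}, we have $v(\partial_jz_i'/z_i'-a_{ij})>0$. So $J=\det(a_{ij})$ in $\kk$, and the integer $\det(a_{ij})$ is non-zero. The numbers $q_i'=v(z_i')=\langle q,a_i\rangle$ are therefore linearly independent over $\QQ$, and $v=v_{\bz',q'}$. Both the $q_i$ and the $q_i'$ form a basis of the value group, so $\det(a_{ij})=\pm1$. By continuity, the identity $v_{\bz,q}=v_{\bz',q'}$ with $q_i'=v_{\bz,q}(z_i')$ holds for all $q$. By symmetry, the assertions on valuations follow.

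Let $\CT_v$ be computed in $\bz$. Every element of $\FF$ is the sum of a Laurent polynomial in $\bz'$ and an element of positive valuation. So it suffices to show that $\CT_v(\bz'^m)=0$ for $m\neq0$. If some $m_i$ is non-zero in $\kk$, then $\bz'^m=m_i^{-1}\partial_i'(\bz'^m)\in E$, and \eqref{eqn:deriv} applies. Otherwise $\kk$ has characteristic $p>0$, and $\bz'^m$ is a $p^e$-th power of a monomial of the previous kind. We conclude by the identity $\CT_v(f^p)=\CT_v(f)^p$.
\end{proof}

Let $\VV$ be a Calabi--Yau atlas. For $h,f\in\FF$, write
\[h\preceq f\quad\text{if}\quad v(h)\geq v(f)\ \text{ for all generic }v.\]
A polytope is determined by the minima on it of a dense set of linear forms. So for non-zero $h,f\in\cU(\VV)$ and any single $t\in\mathbb T$, Lemma \ref{lem:charts} gives
\begin{equation}\label{eqn:order}
h\preceq f\iff \sP_h^t\subseteq\sP_f^t.
\end{equation}

\subsection{Replacing a numerator}
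The following statement is the main step. We write $[\bz^m]f$ for the coefficient of $\bz^m$ in $f$.

\begin{proposition}\label{prop:replace}
Let $\VV$ be a Calabi--Yau atlas, and let $f,g\in\cU(\VV)$ with $f\neq0$. Then there is $h\in\cU(\VV)$ such that $h\preceq f$ and $\CT_v(h/f)=\CT_v(g/f)$ for all generic $v$.
\end{proposition}

\begin{proof}
We may assume $g\neq0$. Fix a chart $\bz=\bz_{t_0}$, and write $f=\sum c_m\bz^m$ and $\sP=\sP_f^{t_0}$. For a vertex $a$ of $\sP$, write $f=c_a\bz^a(1-\epsilon_a)$ and put
\[\rho_a=\sum_{j\geq0}[\bz^a](g\epsilon_a^j).\]
The sum is finite, with a bound depending only on the supports of $f$ and $g$. Suppose that the generic weight $q$ attains its minimum on $\sP$ at $a$, and let $v=v_{\bz,q}$. Then $\CT_v(g/f)=\rho_a/c_a$, while $\CT_v(h/f)=([\bz^a]h)/c_a$ for any $h$ supported in $\sP$. So we have to find $h\in\cU(\VV)$ such that
\begin{equation}\label{eqn:goal}
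h\text{ is supported in }\sP,\quad\text{and}\quad[\bz^a]h=\rho_a\text{ for every vertex $a$ of $\sP$}.
\end{equation}

{\em Step 1: $\kk$ is finite, of characteristic $p$.} The monomials $\bz^m$ with $m\in\{0,\ldots,p-1\}^r$ form a basis of $\FF$ over $\FF^p$. The $\partial_j$ are $\FF^p$-linear and diagonal in this basis. Hence $E$ is the $\FF^p$-span of these monomials with $m\neq0$, and $\FF=\FF^p\oplus E$. Define the Cartier operator $\varphi\colon\FF\to\FF$ by the condition $u-\varphi(u)^p\in E$. It does not depend on the chart, and in every chart we have
\[\varphi\Big(\sum_m d_m\bz_t^m\Big)=\sum_m d_{pm}^{1/p}\,\bz_t^m.\]
So $\varphi$ preserves $\cU(\VV)$. Let $Q=p^n$ be a large power of $|\kk|$, and put
\[h=\varphi^n(f^{Q-1}g)\in\cU(\VV).\]
Since $c^Q=c$ on $\kk$, we have $[\bz^m]h=[\bz^{Qm}](f^{Q-1}g)$. Thus $h$ is supported in $(1-\frac1Q)\sP+\frac1Q\sP_g^{t_0}$. For large $Q$, all lattice points of this polytope lie in $\sP$.

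For each vertex $a$, fix a generic $v=v_{\bz,q}$ as above and expand $g/f$ with respect to it. As $f^Q=\sum c_m\bz^{Qm}$, we obtain
\[[\bz^a]h=[\bz^{Qa}]\big(f^Q\cdot g/f\big)=\sum_mc_m\,[\bz^{Q(a-m)}](g/f).\]
If $c_m\neq0$ and $m\neq a$, then $\langle q,Q(a-m)\rangle<v(g/f)$ for large $Q$, so this term vanishes. Hence $[\bz^a]h=c_a\CT_v(g/f)=\rho_a$, and \eqref{eqn:goal} holds.

{\em Step 2: $\kk$ is arbitrary.} Condition \eqref{eqn:goal} and the conditions $h\in\kk[\bz_t^{\pm1}]$ define affine subspaces of a finite-dimensional space. If their intersection is empty, so is that of finitely many of them. We may therefore assume that $\mathbb T$ is finite.

Let $D_t'\in\kk[\bz_t]$ be a common denominator of all the coordinates of all the charts and their inverses. The algebra $A$ generated by all the rings $\kk[\bz_t,1/D_t']$ is the localization of any one of them at the elements $D_s'$, $s\in\mathbb T$. So for each $t$ we have $A=\kk[\bz_t,1/D_t]$ for a non-zero polynomial $D_t$, divisible by the coordinates of $\bz_t$.

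Choose $N$ such that $G_{t,m}=D_t^N\bz^m$ lies in $\kk[\bz_t]$ for all $t$ and all $m\in\sP\cap\ZZ^r$. Newton polytopes add under multiplication. So if $h=\sum_{m\in\sP\cap\ZZ^r}\xi_m\bz^m$ is a Laurent polynomial in $\bz_t$, then its exponents in that chart lie in a finite set $\Sigma_t$ which depends only on $N$ and the supports of $D_t$ and the $G_{t,m}$. Our problem is thus the finite linear system
\begin{equation}\label{eqn:system}
\xi_a=\rho_a\ \ (a\text{ a vertex of }\sP),\qquad
\sum_{m\in\sP\cap\ZZ^r}\xi_mG_{t,m}=D_t^N\sum_{m\in\Sigma_t}\xi_{t,m}\bz_t^m\ \ (t\in\mathbb T)
\end{equation}
in the unknowns $\xi_m$ and $\xi_{t,m}$, where we compare coefficients in $\bz_t$.

Suppose that it has no solution. Then some $\kk$-linear combination of its equations reads $0=1$. Choose a finitely generated subring $R\subseteq\kk$ such that:
\begin{itemize}
\item $R$ contains the coefficients of this linear combination;
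\item the non-zero coefficients of the $D_t$, of the $G_{t,m}$, and of $f$ and $g$ in all charts are units of $R$;
\item the ring $A_R=R[\bz_t,1/D_t]$ does not depend on $t$.
\end{itemize}
The last condition can be met because it asks for finitely many elements of $A$ to be polynomials over $R$ in given generators.

Let $\kappa$ be the quotient of $R$ by a maximal ideal. It is a finite field. The ring $A_R\otimes_R\kappa=\kappa[\bz_t,1/D_t]$ is a domain, and each $\bz_t$ reduces to a chart of its fraction field. The identities $\Omega_{\bz_t}=\pm\Omega_\bz$ of Lemma \ref{lem:charts} hold in the free $A_R$-module $\Omega^r_{A_R/R}$, since it embeds in $\Omega^r_{\FF/\kk}$. Hence the reduced charts form a Calabi--Yau atlas over $\kappa$. The reductions of $f$ and $g$ lie in its coordinate algebra, and all supports are unchanged. So the reduction of \eqref{eqn:system} is the corresponding system over $\kappa$. It has a solution by Step 1, which contradicts the relation $0=1$.
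\end{proof}

\subsection{Orthogonalization}
The next step is formal, and we state it in the generality needed for Section \ref{sec:pairs}. Let $\FF\supseteq\kk$ be any field extension. Let $\cV$ be a non-empty family of real valuations $v$ of $\FF$, trivial on $\kk$ and with residue field $\kk$. Suppose that each member of the family comes with a $\kk$-linear map $\CT_v\colon\FF\to\kk$ such that
\[\CT_v(1)=1,\qquad\CT_v(f)=0\ \text{ if }v(f)>0.\]
Thus $\CT_v(f)$ is the residue class of $f$ when $v(f)\geq0$. Define $\preceq$ and orthogonal bases using all $v\in\cV$. For a subspace $U\subseteq\FF$ and $f\in U$, put $U_{\preceq f}=\{h\in U\mid h\preceq f\}$. We consider two conditions.
\begin{itemize}
\item[(H1)] The space $U_{\preceq f}$ is finite-dimensional for all $f\in U$.
\item[(H2)] For all $f,g\in U$ with $f\neq0$, there is $h\in U_{\preceq f}$ with $\CT_v(h/f)=\CT_v(g/f)$ for all $v\in\cV$.
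\end{itemize}

\begin{proposition}\label{prop:formal}
Let $U\subseteq\FF$ be a subspace satisfying {\rm(H1)}.
\begin{itemize}
\item[(i)] Let $\cB$ be an orthogonal basis of $U$ and $v\in\cV$. Then $f=\sum_b\CT_v(f/b)\,b$ for all $f\in U$, and $b\preceq f$ for each $b$ which occurs. Moreover, $v$ is injective on $\cB$.
\item[(ii)] Any two orthogonal bases of $U$ agree up to rescaling.
\item[(iii)] If {\rm(H2)} holds, then $U$ has an orthogonal basis.
\end{itemize}
\end{proposition}

\begin{proof}
Call a non-zero $e\in U$ {\em pure} if $\CT_v(g/e)$ is independent of $v\in\cV$ for every $g\in U$, and denote this number by $\lambda_e(g)$. For pure $e$ and $g\in U$ we have
\begin{equation}\label{eqn:pure}
v(g)=v(e)\text{ for some }v\ \Longrightarrow\ \lambda_e(g)\neq0\ \Longrightarrow\ e\preceq g.
\end{equation}
Indeed, the first condition makes $\CT_v(g/e)$ a non-zero residue class, and the second forces $v(g/e)\leq0$ for every $v$. Fix $v_0\in\cV$.

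(i) By orthogonality, $\CT_v(f/b)$ is the coefficient of $b$ in $f$. So each $b\in\cB$ is pure, and the other claims follow from \eqref{eqn:pure}.

(ii) Let $\cB,\cB'$ be orthogonal bases. We show by induction on $\dim U_{\preceq c}$ that an element $c$ of either basis is proportional to an element of the other. Say $c\in\cB$, and write $c=\sum\lambda_{b'}(c)\,b'$ with $b'\in\cB'$. By (i), every $b'$ which occurs satisfies $b'\preceq c$, and exactly one of them has $v_0(b')=v_0(c)$. Any other has $v_0(b')>v_0(c)$, so $U_{\preceq b'}\subsetneq U_{\preceq c}$. By induction it is proportional to an element of $\cB\setminus\{c\}$, whence $\lambda_{b'}(c)=0$. So only one $b'$ occurs.

(iii) Let $\Gamma=v_0(U\setminus\{0\})$. For $\gamma\in\Gamma$, let $d(\gamma)$ be the least value of $\dim U_{\preceq e}$ among $e\in U$ with $v_0(e)=\gamma$. Call $e$ {\em minimal} if $\dim U_{\preceq e}=d(v_0(e))$.

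{\em Minimal elements are pure.} Let $e$ be minimal and $g\in U$. Apply (H2) to $e$ and $g$ to obtain $h$. Put $c=\CT_{v_0}(g/e)$ and $h'=h-ce$. Then $h'\preceq e$ and $v_0(h')>v_0(e)$. Suppose that $c_1=\CT_{v_1}(h'/e)\neq0$ for some $v_1\in\cV$. Then $e'=e-h'/c_1$ satisfies
\[e'\preceq e,\qquad v_0(e')=v_0(e),\qquad v_1(e')>v_1(e).\]
So $U_{\preceq e'}\subsetneq U_{\preceq e}$, contradicting minimality. Hence $\CT_v(g/e)=\CT_v(h/e)=c$ for all $v$.

{\em Construction.} By induction on $d(\gamma)$, we construct minimal elements $b_\gamma$ with $v_0(b_\gamma)=\gamma$. Choose a minimal $e$ with $v_0(e)=\gamma$. Put $W=U_{\preceq e}$ and $\Delta=v_0(W\setminus\{0\})\setminus\{\gamma\}$. This is a finite set of numbers greater than $\gamma$. For $\delta\in\Delta$, every minimal element of value $\delta$ lies in $W$, by \eqref{eqn:pure} applied to some $g\in W$ of value $\delta$. As $\delta>\gamma$, it follows that $d(\delta)<d(\gamma)$. So $b_\delta$ is already defined, and it lies in $W$. The matrix $(\lambda_{b_\delta}(b_\varepsilon))_{\delta,\varepsilon\in\Delta}$ is unitriangular, since its entries vanish for $\varepsilon>\delta$. Hence there is a unique
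\[b_\gamma\in e+\sum_{\varepsilon\in\Delta}\kk b_\varepsilon\quad\text{with}\quad\lambda_{b_\delta}(b_\gamma)=0\ \text{ for all }\delta\in\Delta.\]
We have $b_\gamma\in W$ and $v_0(b_\gamma)=\gamma$, so $b_\gamma$ is minimal.

{\em Verification.} If $\delta\in\Gamma\setminus\{\gamma\}$ and $\lambda_{b_\delta}(b_\gamma)\neq0$, then $b_\delta\in W$ by \eqref{eqn:pure}. So $\delta\in\Delta$, contrary to the construction. Thus the $b_\gamma$ satisfy the orthogonality relations, and they are linearly independent. Finally, let $f\in U$. Since the residue field is $\kk$, the valuation $v_0$ takes exactly $\dim U_{\preceq f}$ values on $U_{\preceq f}\setminus\{0\}$. For each such value $\delta$ we have $b_\delta\in U_{\preceq f}$ by \eqref{eqn:pure}. These elements therefore span $U_{\preceq f}$, which contains $f$.
\end{proof}

\subsection{Proofs of the main results}

\begin{theorem}\label{thm:main}
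Let $\VV$ be a Calabi--Yau atlas. Then $\cU(\VV)$ has an orthogonal basis $\cB$, unique up to rescaling, and it has properties {\rm(i)--(iv)} of Theorem \ref{intro-main}. Moreover, every generic valuation is injective on $\cB$.
\end{theorem}

\begin{proof}
Take $U=\cU(\VV)$, and let $\cV$ be the set of generic valuations. Condition (H1) follows from \eqref{eqn:order}, and (H2) is Proposition \ref{prop:replace}. Proposition \ref{prop:formal} gives existence, uniqueness, property (ii) and the last assertion. Each $b$ occurring in $f$ has $\sP_b^t\subseteq\sP_f^t$ by \eqref{eqn:order}. This gives one inclusion in (iii), and the other is obvious.

If $u=\bz_t^m$ is a global monomial, then each $b$ occurring in $u$ has $\sP_b^t=\{m\}$, so it is proportional to $u$. This proves (i).

Let $\sigma$ be an automorphism as in (iv). Lemma \ref{lem:charts}, applied to $\bz_t$ and $\sigma(\bz_t)$, shows that $v\circ\sigma$ is generic for each generic $v$ and that $\CT_{v\circ\sigma}=\CT_v\circ\,\sigma$. So $\sigma(\cB)$ is an orthogonal basis, and uniqueness applies.
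\end{proof}

A Laurent monomial is {\em proper} if it has a negative exponent. The next statement extends \cite[Corollary 1.5]{Cao26}.

\begin{corollary}\label{cor:avoid}
Let $b\in\cB$ and $t\in\mathbb T$. Suppose that $b$ is not proportional to a Laurent monomial in $\bz_t$. Then no global monomial $\bz_t^m$ appears in the expansion of $b$ in the chart $\bz_t$. If the coordinates of $\bz_t$ lie in $\cU(\VV)$, then $b$ is a linear combination of proper Laurent monomials in $\bz_t$.
\end{corollary}

\begin{proof}
The coefficient of $\bz_t^m$ in $b$ is $\CT_v(b/\bz_t^m)$, which vanishes by orthogonality.
\end{proof}

Let $\QQ_{\rm sf}(\bz)$ be the semifield of ratios of non-zero polynomials in $\bz$ with non-negative integer coefficients. A positive space, in the sense of \cite{Cao26}, is a family of charts over $\QQ$ which all generate the same semifield.

\begin{theorem}\label{thm:positive}
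Let $\bz,\bz'$ be charts over $\QQ$ with $\QQ_{\rm sf}(\bz)=\QQ_{\rm sf}(\bz')$. Then $\Omega_{\bz'}=\pm\Omega_\bz$.
\end{theorem}

\begin{proof}
We first show that $\bz$ and $\bz'$ have the same monomial valuations. Let $v=v_{\bz,q}$ be generic, and put $q_i'=v(z_i')$ and $v'=v_{\bz',q'}$. On the common semifield, both $v$ and $v'$ take sums to minima, because no cancellation occurs. They agree on the $z_i'$, hence on the whole semifield. So $q_i=v'(z_i)\in\sum_j\ZZ q_j'$ for all $i$. It follows that $q'$ is generic and $v=v'$. The claim follows by continuity and symmetry.

Write $\Omega_{\bz'}=J\Omega_\bz$. By \eqref{eqn:deriv}, $v(J)\geq0$ for all generic $v$. So it suffices to prove that $J\in\QQ[\bz^{\pm1}]$. Then its Newton polytope is $\{0\}$, and Lemma \ref{lem:charts} gives $J=\pm1$.

Let $\pi$ be a prime element of $\QQ[\bz^{\pm1}]$, with local ring $\mathcal O$, valuation $w$ and residue field $\kappa$. We show that $J\in\mathcal O$. A monomial change of $\bz'$ by an element of ${\rm GL}_r(\ZZ)$ keeps its monomial valuations and changes $J$ at most by a sign. So we may assume that $z_2',\ldots,z_r'\in\mathcal O^\times$ and $z_1'=\pi^nu$ with $u\in\mathcal O^\times$. Then
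\[\Omega_{\bz'}=n\,\frac{d\pi}{\pi}\wedge\alpha+\frac{du}{u}\wedge\alpha,\qquad\alpha=\frac{dz_2'}{z_2'}\wedge\cdots\wedge\frac{dz_r'}{z_r'}\in\Omega^{r-1}_{\mathcal O/\QQ}.\]
If $n=0$, we are done. Let $n\neq0$. If the images of $z_2',\ldots,z_r'$ in $\kappa$ were algebraically independent, then $w$ would be the monomial valuation of weight $(n,0,\ldots,0)$ for $\bz'$. It would then be monomial for $\bz$, which is impossible since $w$ is non-trivial and $w(z_i)=0$ for all $i$. So these images are algebraically dependent, and $\alpha$ maps to zero in $\Omega^{r-1}_{\kappa/\QQ}$. This means that $\alpha\in\pi\,\Omega^{r-1}_{\mathcal O/\QQ}+d\pi\wedge\Omega^{r-2}_{\mathcal O/\QQ}$. Hence $d\pi\wedge\alpha$ is divisible by $\pi$, and $J\in\mathcal O$.
\end{proof}

In \cite{Cao26}, global monomials are required to be Laurent polynomials over $\ZZ$ in all charts. If two of them are proportional, then the ratio and its inverse are positive integers, so they are equal. Theorems \ref{thm:main} and \ref{thm:positive} therefore imply \cite[Theorem 1.6]{Cao26}.

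\begin{remark}\label{rmk:integral}
Let $\kk=\QQ$, and fix a chart and a generic valuation $v_0$. Suppose that $\cU(\VV)$ has some valuatively independent basis whose elements have integer coefficients in this chart and $v_0$-leading coefficient $1$. Then $\cB$, normalized in the same way, spans the same $\ZZ$-module. Indeed, the elements of the given basis are minimal, so they can serve as the elements $e$ in the proof of Proposition \ref{prop:formal}(iii). By induction each $1/b_\delta$ has an expansion with integer coefficients, so the unitriangular systems solved there are integral.
\end{remark}

\section{Canonical bases for log Calabi--Yau pairs}\label{sec:pairs}

In this section $\kk=\CC$. A {\em log Calabi--Yau pair} is a log canonical pair $(X,D)$, with $X$ normal and projective of dimension $r\geq1$ and $D$ reduced, such that $\dv\Omega=-D$ for some rational $r$-form $\Omega$. It has {\em maximal boundary} if the boundary of a dlt modification has a zero-dimensional stratum. We assume this, and put $\FF=\CC(X)$.

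\subsection{Constant terms at corners}
A {\em corner} consists of a point $x$ on a smooth variety $X'$ birational to $X$ and a regular system of parameters $\by=(y_1,\ldots,y_r)$ at $x$, such that $\Omega=u\,\Omega_\by$ with $u$ a unit at $x$. Let $q\in\RR_{>0}^r$ be generic. The inclusion $\mathcal O_{X',x}\subseteq\CC[[\by]]$ extends to an embedding of $\FF$ in the field of series in $\by^{\pm1}$ with finitely many terms of $q$-weight below any bound. This defines a valuation $v$ with residue field $\CC$, and we put
\[\CT_v(f)=\frac{[\by^0](uf)}{u(x)}.\]
Let $\cV$ be the family obtained from all corners and all such $q$. It is non-empty, and it involves no choices. Orthogonality refers to this family.

The log canonical places of $(X,D)$ are the quasi-monomial valuations at the strata of a dlt modification; see \cite[Section 2.2]{BL26}. Every stratum contains a zero-dimensional one, because all minimal strata have the same dimension \cite[Theorem 4.40]{Kol13}. Hence
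\begin{equation}\label{eqn:dense}
\text{every log canonical place is a pointwise limit of valuations in $\cV$.}
\end{equation}

We use the following facts from \cite[Section 3.2]{Del71}, for a smooth variety $Y$ of dimension $r$. An $r$-form on $Y$ is {\em logarithmic} if it is regular on $Y$ and has at most simple poles on a compactification with simple normal crossing boundary.
\begin{itemize}
\item[(D1)] This notion is independent of the compactification and is preserved by restriction to open subsets. The logarithmic $r$-forms map onto $F^rH^r(Y,\CC)$.
\item[(D2)] The weights of $H^r(Y,\CC)$ are at most $2r$, and ${\rm Gr}^W_{2r}$ has type $(r,r)$. Hence $H^r(Y,\CC)=F^r+W_{2r-1}$.
\item[(D3)] Restriction to open subsets preserves $W$. Classes in $W_{2r-1}$ have zero residue at each zero-dimensional boundary stratum, that is, they integrate to zero over a small torus around it.
\end{itemize}
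Lifting top-weight classes to logarithmic forms, as in (D2), also underlies the canonical forms of Brown and Dupont \cite{BD25}.

\subsection{Existence and uniqueness}
For a Weil divisor $L$, we regard $H^0(X,\mathcal O_X(L))$ as the space of $f\in\FF$ with $f=0$ or $\dv f+L\geq0$. Since orthogonality involves only ratios, the resulting basis of sections depends only on the sheaf $\mathcal O_X(L)$.

\begin{theorem}\label{thm:pairs}
Let $U$ be $H^0(X,\mathcal O_X(L))$ or $\mathcal O(X\setminus D)$. Then $U$ has an orthogonal basis, unique up to rescaling. It is valuatively independent for all log canonical places of $(X,D)$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:formal} and \eqref{eqn:dense}, it suffices to check (H1) and (H2). Condition (H1) is clear for $H^0(X,\mathcal O_X(L))$. The components of $D$ are log canonical places. So by \eqref{eqn:dense}, the relation $h\preceq f$ bounds the poles of $h$ along $D$, which gives (H1) for $\mathcal O(X\setminus D)$. The latter space is the union of the spaces $H^0(X,\mathcal O_X(ND))$, so it remains to prove (H2) for $H^0(X,\mathcal O_X(L))$.

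Let $f,g$ lie in this space, with $f\neq0$. Put $Z=\dv f+L$, and let $Y$ be the smooth locus of $X\setminus\Supp(D+Z)$. The form $\omega=(g/f)\Omega$ is regular on $Y$. By (D1) and (D2), there is a logarithmic form $\eta$ on $Y$ such that the class of $\omega-\eta$ lies in $W_{2r-1}H^r(Y,\CC)$. Put $h=f\eta/\Omega$. If $\eta\neq0$, then
\[\dv h+L=Z+D+\dv\eta\geq0,\]
because $\eta$ has at most simple poles, and only along $\Supp(D+Z)$. So $h\in H^0(X,\mathcal O_X(L))$.

Let $v\in\cV$ be given by a corner $(X',x,\by)$ and a weight $q$. Choose $0\neq a\in\mathcal O_{X',x}$ such that, near $x$, the locus $a\neq0$ is identified with an open subset of $Y$. We reduce to the case where $a$ is a monomial times a unit. The monomials in the Taylor series of $a$ generate an ideal, which is generated by finitely many of them, say $\by^{m_1},\ldots,\by^{m_s}$. We number them so that $m_1$ has the least $q$-weight. Since $q$ is generic, it lies in the interior of a unimodular cone in $\RR^r_{\geq0}$ on which all $m_i-m_1$ are non-negative. The corresponding toric modification has a corner whose parameters are Laurent monomials in $\by$. It defines the same $v$ and the same $\CT_v$, and there $a/\by^{m_1}$ is a unit.

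After this reduction, $x$ has a Zariski neighbourhood $X''$ on which $y_1\cdots y_r=0$ is a simple normal crossing divisor, and such that its complement $Y'$ in $X''$ is an open subset of $Y$. By resolution of singularities, $Y'$ has a compactification with simple normal crossing boundary which contains $X''$. By (D1), $\eta/\Omega_\by$ is regular at $x$. Thus $v(h/f)=v(\eta/\Omega)\geq0$. Let $\gamma\subseteq Y'$ be the torus $|y_1|=\cdots=|y_r|=\varepsilon$ near $x$, with $\varepsilon$ small. By Cauchy's formula and (D3),
\[(2\pi i)^r\,u(x)\,\big(\CT_v(g/f)-\CT_v(h/f)\big)=\int_\gamma(\omega-\eta)=0.\]
As $v$ was arbitrary, (H2) holds.
\end{proof}

\section{Examples and applications}\label{sec:application}

\subsection{Calabi--Yau atlases from mutations}
Suppose that a chart $\bx'$ is obtained from $\bx$ by replacing one coordinate $x_k$ with $P/x_k$, where $P\neq0$ depends only on the other coordinates. Then $\Omega_{\bx'}=-\Omega_\bx$. So the clusters of a totally sign-skew-symmetric cluster algebra \cite{FZ02} form a Calabi--Yau atlas over $\QQ$. Likewise, the clusters of an LP algebra over $S$ form one over the fraction field of $S$. The $Y$-clusters of a $Y$-pattern form one by Theorem \ref{thm:positive}.

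\begin{corollary}\label{cor:cluster}
Every upper cluster algebra over $\QQ$ has a canonical basis which contains all cluster monomials up to scalars. A subset of it is a basis of the upper cluster algebra in which any given set of frozen variables is not inverted.
\end{corollary}

\begin{proof}
Cluster monomials are global monomials by the Laurent phenomenon, so Theorem \ref{thm:main} applies. The subalgebra in the second statement is defined by inequalities $v(f)\geq0$ for certain monomial valuations $v$. So it is spanned by basis elements, by valuative independence.
\end{proof}

\begin{example}\label{ex:kronecker}
Consider the Kronecker cluster algebra over $\QQ$, with exchange relations $x_{i-1}x_{i+1}=x_i^2+1$. It equals its upper cluster algebra \cite{BFZ05}. The element
\[\ell=\frac{x_i}{x_{i+1}}+\frac{x_{i+1}}{x_i}+\frac1{x_ix_{i+1}}\]
does not depend on $i$, and the cluster monomials together with the powers $\ell^n$, $n\geq1$, form a basis \cite{SZ04}. In any cluster, all terms of $\ell^n$ have total degree at most $0$. So $\QQ[\ell]$ is the common kernel of the functionals $\CT_v(-/u)$, where $u$ runs over the non-constant cluster monomials. The remaining elements of $\cB$ therefore form an orthogonal basis of $\QQ[\ell]$.

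For generic $v$ we have $v(\ell)<0$, and $\CT_v(\ell^n)$ is the constant term of $(w+w^{-1})^n$ for $n\geq0$. Hence, for any rational function $R$, the number $\CT_v(R(\ell))$ is the constant term of $R(w+w^{-1})$ expanded at $w=0$. Define $T_n\in\QQ[\ell]$ by $T_n(w+w^{-1})=w^n+w^{-n}$, and put
\[b_n=\prod_{i\in I}T_{2^i},\qquad\text{where }n=\sum_{i\in I}2^i\text{ is the binary expansion of $n\geq0$}.\]
If $i$ is the lowest binary digit in which $m$ and $n$ differ, then $b_n/b_m$ is an odd function of $w^{2^i}$. So its constant term is zero. By Proposition \ref{prop:formal}(ii), the canonical basis consists of the cluster monomials and the $b_n$ with $n\geq1$.

The theta basis consists of the cluster monomials and the $T_n$ with $n\geq1$; see \cite[Section 1]{CMMM25}. As $b_3=T_3+T_1$, the two bases are different.
\end{example}

\subsection{Laurent phenomenon algebras of finite type}
Let $\mathcal A$ be an LP algebra of rank $n$ over a unique factorization domain $S$, with clusters $\bx_t$. Let $\cU_S=\bigcap_tS[\bx_t^{\pm1}]$ be its upper LP algebra. We need only the following properties \cite[Section 2 and Theorem 5.1]{LP16}.
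\begin{itemize}
\item[(L1)] The $S$-algebra $\mathcal A$ is generated by the cluster variables, and $\mathcal A\subseteq\cU_S$.
\item[(L2)] In every cluster, every variable $x_k$ can be exchanged for $x_k'=P/x_k$, where $P$ is a non-zero non-unit of $S[x_j^{\pm1}\mid j\neq k]$. The result is a cluster, and any two clusters are connected by such exchanges.
\end{itemize}
They also hold for totally sign-skew-symmetric cluster algebras, with $S$ the ring of Laurent polynomials over $\ZZ$ in the frozen variables.

We identify cluster variables, and cluster monomials, which differ by a unit of $S$. The {\em cluster complex} is the simplicial complex whose maximal simplices are the clusters. An LP algebra of finite type has finitely many clusters.

We work with the Calabi--Yau atlas $\{\bx_t\}$ over the fraction field $\kk$ of $S$. Fix a generic valuation $v$, and identify its value group with $\ZZ^n$. Write ${\bf g}(f)\in\ZZ^n$ for the vector corresponding to $v(f)$. By Lemma \ref{lem:charts}, the vectors ${\bf g}(x_{1;t}),\ldots,{\bf g}(x_{n;t})$ form a basis of $\ZZ^n$ for each $t$. Let $\sigma_t\subseteq\RR^n$ be the cone which they span.

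\begin{proposition}\label{prop:fan}
Distinct cluster monomials have distinct vectors ${\bf g}$. The cones $\sigma_t$ and their faces form a simplicial fan which realizes the cluster complex.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:main}, two cluster monomials with the same vector are proportional over $\kk$. By (L1), the ratio and its inverse lie in $S$. This proves the first claim.

A lattice point of $\sigma_t\cap\sigma_{t'}$ therefore gives an equality $\bx_t^a=\varepsilon\bx_{t'}^{a'}$ with $a,a'\in\mathbb N^n$ and $\varepsilon\in S^\times$. Let $a_i>0$. Then $x_{i;t}$ divides a unit of $S[\bx_{t'}^{\pm1}]$, so it equals $\bx_{t'}^c$ up to a unit of $S$, for some $c\in\ZZ^n$. It is a Laurent polynomial over $S$ in each cluster adjacent to $\bx_{t'}$, and the elements $P$ in (L2) are non-units. Hence $c\in\mathbb N^n$.

In the same way, each $x_{j;t'}$ with $c_j>0$ equals $\bx_t^{d_j}$ up to a unit, with $0\neq d_j\in\mathbb N^n$. Now $\sum_jc_jd_j$ is the $i$-th unit vector, so $c$ is a unit vector. Thus $x_{i;t}$ belongs to both clusters. It follows that the rational cone $\sigma_t\cap\sigma_{t'}$ is the common face spanned by the vectors of the common variables.
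\end{proof}

\begin{theorem}\label{thm:finite}
Suppose that $\mathcal A$ has finitely many clusters.
\begin{itemize}
\item[(i)] The cluster monomials form an $S$-basis of $\cU_S$. In particular, $\mathcal A=\cU_S$.
\item[(ii)] The fan of Proposition \ref{prop:fan} is the normal fan of a simple polytope. Hence the cluster complex is the boundary complex of the dual simplicial polytope.
\end{itemize}
\end{theorem}

\begin{proof}
Consider an exchange $x_kx_k'=P$ in a cluster $\bx$, and let $c\,\bx^a$ be the $v$-leading term of $P$. Then
\begin{equation}\label{eqn:wall}
{\bf g}(x_k)+{\bf g}(x_k')=\sum_{j\neq k}a_j\,{\bf g}(x_j).
\end{equation}
So every facet of a maximal cone has maximal cones on both sides. The support of the fan is closed, and it contains a neighbourhood of each of its points outside the cones of codimension at least two. The complement of these finitely many cones is connected and dense. Hence the fan is complete.

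(i) Linear independence follows from Proposition \ref{prop:fan}. Let $0\neq f\in\cU_S$. Since the fan is complete and unimodular, ${\bf g}(f)={\bf g}(u)$ for some cluster monomial $u=\bx_t^m$. The leading term of $f$ in the chart $\bx_t$ is then $su$ with $s\in S$. By \eqref{eqn:order} we have $u\preceq f$. So $f-su\in\cU_S$ satisfies $f-su\preceq f$ and $v(f-su)>v(f)$. We repeat this step. The process stops, because $v$ takes only finitely many values on global functions $h\preceq f$. So $f$ is an $S$-linear combination of cluster monomials.

(ii) By \cite[Lemma 2.1]{CFZ02}, a complete simplicial fan is the normal fan of a simple polytope if it carries a piecewise linear function which is strictly convex across every wall. In view of \eqref{eqn:wall}, we need a real function $\psi$ on the cluster variables such that
\[\delta(\psi)\coloneqq\psi(x_k)+\psi(x_k')-\sum_{j\neq k}a_j\psi(x_j)>0\]
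for each of the finitely many walls. Fix one exchange for each wall. Any valuation $w$ of the ambient field which vanishes on $S^\times$ is a function on the cluster variables, and $\delta(w)=w(P/\bx^a)$. Call a wall {\em degenerate} if $P=c\,\bx^a$. In that case $c$ is a non-unit of $S$, by (L2).

Let $w$ be a monomial valuation. By Lemma \ref{lem:charts}, it is monomial for every cluster. So $\delta(w)\leq0$ at all walls, with equality at the degenerate ones. At any given non-degenerate wall, $\delta(w)<0$ for a suitable $w$, since $P$ has at least two terms. Summing the functions $-w$ over finitely many $w$, we obtain $\psi_1$ with $\delta(\psi_1)>0$ at the non-degenerate walls and $\delta(\psi_1)=0$ at the degenerate ones.

For each degenerate wall, choose a prime $\pi$ of $S$ dividing $c$, and extend $\ord_\pi$ to a real valuation $w$ of the ambient field. Then $\delta(w)\geq0$ at all degenerate walls, and $\delta(w)>0$ at the chosen one. Let $\psi_2$ be the sum of these functions. For large $N$, the function $\psi=N\psi_1+\psi_2$ satisfies $\delta(\psi)>0$ at every wall.
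\end{proof}

\begin{remark}
Daisey \cite{Dai26a} proved that every LP algebra with a linear seed is of finite type. Theorem \ref{thm:finite} thus applies to all linear LP algebras, with arbitrary coefficients.
\end{remark}

\end{document}
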